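# Local rigidity of all ellipses, from any rotation band, in the Hausdorff topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be any ellipse, the disc included, and let $I\subset(0,1/2)$ be any nonempty open interval. We prove that a positively curved $C^2$ billiard table that is rationally integrable on $I$ and Hausdorff-close to $E$ is an ellipse. No bound on the curvature or on higher derivatives is assumed. For arbitrary $I$, this was known only for noncircular $E$ and under an $H^r$ bound with $r>11/2$.

## 1. Introduction

A *table* is a compact convex plane domain whose boundary is $C^2$ with positive curvature. Fix a nonempty open interval $I\subset(0,1/2)$. A table is *$I$-integrable* if, for every rational $\rho\in I$, its billiard map has a rotational invariant curve of rotation number $\rho$ consisting of periodic points. An integrable rational caustic provides such a curve, but we do not require the curve to come from a convex caustic.

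**Previous results.** Local rigidity has been proved in the following cases, each assuming $C^1$-smallness and a bound on a high norm.

- Avila–De Simoi–Kaloshin [ADK] (small eccentricity) and Kaloshin–Sorrentino [KS] (every ellipse) use the caustics $1/q$, $q\ge3$.
- For rotation numbers below $1/q_0$, Huang–Kaloshin–Sorrentino [HKS] treat small positive eccentricity, unconditionally for $q_0\le5$. Koval [K] treats every $q_0$, for positive eccentricities outside a locally finite set, under a $C^{39}$ bound.
- Huang [H, Theorem 1.2] treats every interval $I$ and every **noncircular** ellipse, under an $H^r$ bound with $r>11/2$.
- For the disc, [H, Remark 1.3] reports a result of Huang under a $C^{16}$ bound. It needs a band $[1/P,1/P+\delta)$ and additional caustics $1/q$ that need not lie in the band.

The nonlocal theorems of Bialy [B], Innami [In], Bialy–Mironov [BM] and Kaloshin–Koudjinan–Zhang [KKZ] need rotation numbers accumulating at $0$ or $1/2$. So does a global near-boundary theorem for smooth tables that I recall being announced by OpenAI in 2026; I have not verified it and do not use it.

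**Theorem 1.** *Let $E$ be any ellipse, possibly a disc, and let $I\subset(0,1/2)$ be any nonempty open interval. There is $\varepsilon=\varepsilon(E,I)>0$ such that every $I$-integrable table within Hausdorff distance $\varepsilon$ of $E$ is an ellipse.*

This improves [H, Theorem 1.2] in three ways.

1. The disc is included, with no hypothesis outside $I$.
2. The $H^r$ regularity, the norm bound and the $C^1$-smallness are replaced by $C^2$ regularity and Hausdorff closeness.
3. Invariant curves replace convex caustics.

**Corollary 2.** *For each $e_0<1$, one $\varepsilon(I,e_0)$ works for all ellipses with major semiaxis $1$ and eccentricity in $[0,e_0]$. A Hausdorff-continuous path of $I$-integrable tables that contains an ellipse consists of ellipses.*

The first assertion follows by compactness. The second holds because ellipses form an open and closed subset of the $I$-integrable tables.

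Our $\varepsilon$ is not effective. We use all rationals in $I$, so we do not improve the sparse variant [H, Theorem 12.2].

**Method.** A localized form of the Hopf argument of [B, BM] controls two derivatives of the perturbation by one. This replaces every a priori bound. We work with the square of the support function, as in [BM, BT]. For noncircular $E$ we then conclude with Huang's linear theorem, quoted in Section 4.

For the disc the linear theorem is false, since the band does not see a Fourier mode $k$ with $kI\cap\mathbb Z=\emptyset$. We instead rescale to a nonlinear problem in formal power series (Section 5). Galois conjugation, used by Koval [K] for a finite linear system, spreads integrability from $I$ to all but finitely many resonances (Section 6). An algebraic argument removes the remaining resonances (Section 7). The proof for the disc does not use [H].

## 2. An integral inequality

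Put $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathbf n(\varphi)=(\cos\varphi,\sin\varphi)$. Let $(\varphi,p)$ denote the oriented line $z\cdot\mathbf n(\varphi)=p$. A table has a support function $h\in C^2(\mathbb T)$ with $h+h''>0$. Reflection at angle $\delta$, at the point with outer normal $\mathbf n(\psi)$, takes the line $\ell_h^-$ to the line $\ell_h^+$, where
$$\ell_h^\pm(\psi,\delta)=\bigl(\psi\pm\delta,\ h(\psi)\cos\delta\pm h'(\psi)\sin\delta\bigr).$$
See [BM, §2]. Both maps are $C^1$ diffeomorphisms from $\mathbb T\times(0,\pi)$ onto the phase cylinder $\{-h(\varphi+\pi)<p<h(\varphi)\}$. The billiard map is $f=\ell_h^+\circ(\ell_h^-)^{-1}$. For a function $F$ of lines, write $F^\pm=F\circ\ell_h^\pm$.

In the variables $\varphi_1=\psi-\delta$ and $\varphi_2=\psi+\delta$, the generating function is $S=2h(\psi)\sin\delta$:
$$p^-=-S_1,\qquad p^+=S_2,\qquad S_{12}=\tfrac12(h+h'')\sin\delta>0.$$
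Both $\ell_h^\pm$ pull $dp\wedge d\varphi$ back to $S_{12}\,d\varphi_1\wedge d\varphi_2$. Direct computation gives, for $u\in\operatorname{span}\{1,e^{2i\varphi},e^{-2i\varphi}\}$,
$$(p^2-u)^+-(p^2-u)^-=(h^2-u)'(\psi)\sin2\delta. \tag{1}$$

We use three standard facts of Birkhoff and Aubry–Mather theory [Ba, MF]; see [BM, §§3–4] for this setting.

- **(T1)** Rotational invariant curves are graphs over $\varphi$, uniformly Lipschitz in each compact part of the phase cylinder of a fixed table. Curves with different rotation numbers are disjoint, and the lower one has the larger rotation number. The rotation number is continuous under uniform limits.
- **(T2)** Orbit segments on such curves maximize $\sum S$ with fixed endpoints.
- **(T3)** Two such curves with the same rotation number coincide if that number is irrational, or if one of them consists of periodic points.

For an $I$-integrable table, let $\gamma_\rho$ be the periodic curve with rotation number $\rho\in I\cap\mathbb Q$. The next inequality has the form of Mukhometov's inequality in integral geometry.

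**Lemma 3.** *Let $W$ be the open annulus between $\gamma_{\rho_1}$ and $\gamma_{\rho_2}$, where $\rho_1<\rho_2$. For every real $\Phi\in C_c^\infty(W)$,*
$$\|\partial_\psi(\Phi^+-\Phi^-)\|_{L^2}\le\|\partial_\delta(\Phi^+-\Phi^-)\|_{L^2}.$$

*Proof.* Every $z\in W$ lies on a rotational invariant curve. Indeed, suppose it lies on no $\gamma_\rho$. Take the infimum of the $\gamma_\rho$ passing above $z$ and the supremum of those passing below. By (T1) these are invariant graphs with the same rotation number in $[\rho_1,\rho_2]$. By (T3) they coincide, so they contain $z$.

Put $\xi=\Phi_p$ and
$$Q(z)=S_{11}\xi(z)^2+2S_{12}\xi(z)\xi(fz)+S_{22}\xi(fz)^2,$$
with $S_{ij}$ evaluated at the reflection $z\mapsto fz$. Vary the angles of $z,\dots,f^nz$ by the values of $\xi$, keeping those of $f^{-1}z$ and $f^{n+1}z$ fixed. By (T2), $\sum_{j=0}^{n-1}Q(f^jz)\le C$, with $C$ independent of $n$ and $z$. Integrate over the invariant set $W$, divide by $n$, and let $n\to\infty$. This gives $\int_WQ\,dp\,d\varphi\le0$.

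In the variables $\varphi_1,\varphi_2$ we have
$$\begin{aligned}\partial_1\Phi^-&=(\Phi_\varphi)^--\xi^-S_{11},&\partial_2\Phi^-&=-\xi^-S_{12},\\ \partial_1\Phi^+&=\xi^+S_{12},&\partial_2\Phi^+&=(\Phi_\varphi)^++\xi^+S_{22}.\end{aligned}$$
Also $\int d\Phi^+\wedge d\Phi^-=0$, because $\Phi^\pm$ are $C^1$ with compact support. Hence, for $g=\Phi^+-\Phi^-$,
$$\begin{aligned}\int\partial_1g\,\partial_2g&=\int\bigl(\partial_1\Phi^+\partial_2\Phi^++\partial_1\Phi^-\partial_2\Phi^--2\,\partial_1\Phi^+\partial_2\Phi^-\bigr)\,d\varphi_1d\varphi_2\\&=\int_W\bigl(Q+(\xi\Phi_\varphi)\circ f-\xi\Phi_\varphi\bigr)\,dp\,d\varphi=\int_WQ\,dp\,d\varphi\le0.\end{aligned}$$
Finally, $4\,\partial_1g\,\partial_2g=g_\psi^2-g_\delta^2$. ∎

## 3. Sequences converging to an ellipse

Suppose Theorem 1 fails. Then there are non-elliptic $I$-integrable tables $\Omega_n\to E$. Through Section 5 we suppress the index $n$. All limits and the symbols $O,o$ refer to $n\to\infty$, and we pass to subsequences freely.

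**Normalization.** Centre $E$ at the origin. The strictly convex function $z\mapsto\int|h-z\cdot\mathbf n|^3d\psi$ has a unique minimizer. For $E$ this is $0$ by symmetry, so for $\Omega_n$ it tends to $0$. Translate $\Omega_n$ so that it equals $0$. Then $h>0$, and the critical point equation says that
$$w:=h^2=\sum_kw_ke^{ik\psi}\quad\text{has}\quad w_{\pm1}=0.$$
Let $\Pi_m$ be the projection onto the modes $|k|\ge m$. Then $\Pi_3w\ne0$, since otherwise $h^2$ is a quadratic form in $\mathbf n$ and $\Omega_n$ is an ellipse.

Hausdorff convergence means that $h\to h_E$ uniformly. The homogeneous extensions of these functions are convex and differentiable away from $0$, so $h\to h_E$ in $C^1$. Thus $\ell_h^\pm\to\ell_{h_E}^\pm$ uniformly on $\mathbb T\times[0,\pi]$.

**The limiting billiard.** Let $a\ge b$ be the semiaxes of $E$. Its first integral $G_E=p^2-h_E(\varphi)^2$ satisfies
$$G_E\circ\ell^\pm_{h_E}=-a^2b^2\sin^2\delta/h_E(\psi)^2. \tag{2}$$
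The orbits with rotation number below $1/2$ fill the curves $\{p>0,\ G_E=-\lambda^2\}$, $0<\lambda<b$. Their rotation number increases continuously and strictly from $0$ to $1/2$. Those with rotation number in $I$ fill
$$W_E=\{p>0,\ G_E\in\Lambda\}$$
for an open interval $\Lambda$. Put $D=(\ell_{h_E}^\pm)^{-1}(W_E)\subset\mathbb T\times(0,\pi/2)$.

Call a continuous function on $D$ *null* if its sum over the reflections of every periodic orbit of $E$ in $W_E$ is zero. Below, the superscripts $\pm$ refer to $\Omega_n$. For $G$ defined on $W_E$, the functions $G^\pm$ are defined on any given compact subset of $D$ once $n$ is large.

**Lemma 4.** *For each $\rho\in I\cap\mathbb Q$, the curve $\gamma_\rho$ of $\Omega_n$ converges uniformly to that of $E$. If $G=G_n$ are continuous on $W_E$ and $G^+-G^-$ converges locally uniformly on $D$, then its limit is null.*

*Proof.* Write $\rho=j/q$ in lowest terms. An orbit on $\gamma_\rho$ has $q$ reflections $(\psi_i,\delta_i)$, with $\sum\delta_i=\pi j$. Any limit of such orbits satisfies
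$$\ell_{h_E}^+(\psi_i,\delta_i)=\ell_{h_E}^-(\psi_{i+1},\delta_{i+1}).$$
If one limiting angle were $0$ or $\pi$, all would equal it, contradicting $0<j<q$. So the limit is an orbit of $E$ with rotation number $\rho$. This proves the first assertion.

Since the curves are graphs, every periodic orbit of $E$ in $W_E$ is such a limit. The sum of $G^+-G^-$ over each approximating orbit telescopes to zero. ∎

For compact $K\subset D$, put $\|F\|_K=\sup_K|F|+\|\nabla F\|_{L^2(K)}$. This norm is submultiplicative.

**Lemma 5.** *There are a compact $K\subset D$ and a constant $C$ with the following property. Let $G=G_n$ be smooth real functions with $G\to G_E$ in $C^1_{\rm loc}(W_E)$. Write*
$$G^+-G^-=\tau'(\psi)\sin2\delta+\mathcal E$$
*with real $\tau\in C^2(\mathbb T)$. Then, for large $n$,*
$$\|\tau''\|_2\le C(1+\|h''\|_2)\bigl(\|\tau'\|_\infty+\|\mathcal E\|_K\bigr).$$

*Proof.* Fix a nonzero smooth real function $\chi$ supported in the interior of a compact interval $\Lambda_1\subset\Lambda$. Put $W_1=\{p>0,\ G_E\in\Lambda_1\}$ and $K=(\ell_{h_E}^\pm)^{-1}(W_1)$. Let $\Phi=\chi(G)$ on $W_1$ and $\Phi=0$ elsewhere.

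For large $n$, the function $\Phi$ is smooth, and $\Phi^\pm$ equals $\chi(G^\pm)$ on $K$ and vanishes off $K$. By Lemma 4, $W_1$ lies between two periodic curves of $\Omega_n$, so Lemma 3 applies.

With $g=G^+-G^-$, we have on $K$
$$\nabla(\Phi^+-\Phi^-)=\chi'(G^+)\nabla g+\bigl(\chi'(G^+)-\chi'(G^-)\bigr)\nabla G^-.$$
The last term has $L^2$ norm at most $C(1+\|h''\|_2)\sup_K|g|$. Moreover $g_\psi=\tau''\sin2\delta+\mathcal E_\psi$ and $g_\delta=2\tau'\cos2\delta+\mathcal E_\delta$. Lemma 3 therefore bounds $\|\chi'(G^+)\,\tau''\sin2\delta\|_{L^2(K)}$ by the asserted right side.

Finally, the integral of $\chi'(G^+)^2\sin^22\delta$ over the fibre of $K$ at $\psi$ converges uniformly in $\psi$. Its limit is continuous and positive by (2). ∎

Apply the lemma to $G=p^2-(w-\Pi_3w)(\varphi)$. By (1) we may take $\tau=\Pi_3w$ and $\mathcal E=0$. Here $\|\tau'\|_\infty\to0$, and $w''=2hh''+2h'^2$ gives $\|h''\|_2\le C(1+\|\tau''\|_2)$. Absorbing the term $\|\tau''\|_2\|\tau'\|_\infty$, we obtain
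$$\|\Pi_3w\|_{H^2}\le C\|(\Pi_3w)'\|_\infty,\qquad\|h\|_{H^2}=O(1). \tag{3}$$

## 4. Noncircular ellipses

We use the following result.

**Linear theorem** (Huang [H, Theorem 1.4]). *Parametrize an ellipse by $(a\cos\vartheta,b\sin\vartheta)$, with $a>b$, and put $\Delta=b^2\cos^2\vartheta+a^2\sin^2\vartheta$. Let $v$ be a real $L^2$ function on it. Suppose that, for each rational $\rho\in I$, the sum of $v$ over the vertices of a periodic orbit of rotation number $\rho$ is almost everywhere independent of the orbit. Then $\Delta\cdot v$ is a trigonometric polynomial in $\vartheta$ of degree at most two.*

We have $\mathbf n(\psi)=(b\cos\vartheta,a\sin\vartheta)/\sqrt\Delta$ and $h_E=ab/\sqrt\Delta$. So the conclusion reads
$$v=u+h_E\,z\cdot\mathbf n,\qquad u\in\operatorname{span}\{1,\cos2\psi,\sin2\psi\},\quad z\in\mathbb R^2. \tag{4}$$

Let $E$ be noncircular. By (3) and compactness of $H^2\subset C^1$, we may assume that $\Pi_3w/\|(\Pi_3w)'\|_\infty$ converges in $C^1$ to some $v=\Pi_3v\ne0$. By (1) and Lemma 4, $v'\sin2\delta$ is null.

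The Hamiltonian flow of $G_E$ commutes with the billiard map of $E$. It has $\dot\varphi=2p>0$ on $W_E$, so it is transitive on each invariant curve there. By (2), on the curve $G_E=-\lambda^2$ it moves each vertex with velocity
$$\dot\psi=p^++p^-=2h_E\cos\delta=(ab/\lambda)\sin2\delta.$$
Nullity therefore says that the sums $\sum v(\psi_i)$ are constant on each periodic curve in $W_E$. Thus (4) holds.

Pairing (4) with $z\cdot\mathbf n$ and using $v=\Pi_3v$ gives $\int h_E(z\cdot\mathbf n)^2=0$. Hence $z=0$, and then $v=0$. This contradiction proves Theorem 1 for noncircular $E$.

## 5. The disc: reduction to a formal problem

Rescale so that $E$ is the unit disc and $w_0=1$ for every $n$. Put $P=\cos(\pi I)\subset(0,1)$. Then $W_E=\mathbb T\times P$ and $D=\mathbb T\times\pi I$. Let $\mathcal O\subset\mathbb C(p)$ consist of the rational functions with no pole in $P$.

Write $x=e^{i\psi}$, $y=e^{i\varphi}$ and $t=e^{i\delta}$. On series in $x$, a prime means $ix\partial_x$. Given $h\in1+x^2\mathbb C[[x]]$ and $F=\sum F_k(p)y^k\in\mathbb C(p)[[y]]$, Taylor expansion at $p=\cos\delta$ defines
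$$F^\pm=F\bigl(xt^{\pm1},\ h\cos\delta\pm h'\sin\delta\bigr)\in\mathbb C(t)[[x]].$$

**Theorem 6.** *Let $(c,\sigma)\in\mathbb C^2\setminus\{0\}$, let $v=\sum_{k\ge3}v_kx^k$, and put $h=(1+cx^2+\sigma v)^{1/2}$. Suppose $U=\sum_{k\ge3}U_k(p)y^k$ has all $U_k\in\mathcal O$ and satisfies*
$$U^+-U^-=v'\sin2\delta. \tag{5}$$
*Then $v=0$.*

We prove this in Sections 6 and 7. Here we show that the sequence $\Omega_n$ would contradict it.

### A universal normal form

Define
$$\mathcal A_k=\{g(p)e^{ik\varphi}:g\in\mathcal O\},\qquad\mathcal B_k=\{g(\cos\delta)\sin\delta\,e^{ik\psi}:g\in\mathcal O\}.$$
For the disc, $U\mapsto U^+-U^-$ is the operator
$$L\bigl(g(p)e^{ik\varphi}\bigr)=2i\sin(k\delta)\,g(\cos\delta)e^{ik\psi}.$$
It vanishes on $\mathcal A_0$ and is injective on $\mathcal A_k$ for $k\ne0$.

Summing over the orbits of the disc shows that the $k$th Fourier coefficient of a null function vanishes at $\delta=\pi\rho$ whenever $\rho\in I\cap\mathbb Q$ and $k\rho\in\mathbb Z$. Hence a null element of $\bigoplus\mathcal B_k$ lies in $\bigoplus L\mathcal A_k$. Choose complements
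$$\mathcal B_k=L\mathcal A_k\oplus\mathcal R_k,\qquad\mathcal R_{-k}=\overline{\mathcal R_k}.$$

Introduce variables $X_k$, $|k|\ge2$. Give $X_k$ *weight* $|k|$ and *charge* $k$, and extend both additively to monomials $X^\nu$. For the formal support function $(1+\sum X_ke^{ik\psi})^{1/2}$, the operator $U\mapsto U^+-U^-$ has a Taylor expansion
$$\mathbf L=L+\sum_{\nu\ne0}X^\nu L_\nu.$$
Since $U^+-U^-$ is odd in $\delta$, the operator $L_\nu$ maps $\mathcal A_k$ into $\mathcal B_{k+\operatorname{charge}\nu}$.

By induction on weight there are unique series $\mathbf U=\sum X^\nu U_\nu$ and $\mathbf R=\sum X^\nu R_\nu$ with
$$\sum_{|k|\ge3}ikX_ke^{ik\psi}\sin2\delta-\mathbf L\mathbf U=\mathbf R, \tag{6}$$
where $U_\nu\in\mathcal A_{\operatorname{charge}\nu}$, $R_\nu\in\mathcal R_{\operatorname{charge}\nu}$, and $U_\nu=0$ in charge zero. Every monomial occurring in $\mathbf U$ or $\mathbf R$ contains some $X_k$ with $|k|\ge3$.

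Let $U_{<m}$ and $R_{<m}$ be the sums of the terms of weight less than $m$, evaluated at $X_k=w_k$. They are real, by uniqueness. The function $R_{<m}$ lies in a finite-dimensional subspace of $\bigoplus_{|k|<m}\mathcal R_k$ that does not depend on $n$. Fix a norm $|\cdot|$ on that subspace.

### Decay of the Fourier coefficients

Fix an integer $N\ge\max(3,1/|I|)$, and put
$$r=\max_{2\le k\le N}|w_k|^{1/k}\to0,\qquad s=\max_{3\le k\le N}|w_k|r^{-k}\in[0,1],$$
with $s=0$ if $r=0$.

**Lemma 7.** *For each $m>N$, we have $\|\Pi_mw\|_{H^2}+|R_{<m}|=O(sr^m)$.*

*Proof.* We use induction on $m$. By the definition of $s$ and the earlier cases, $w_k=O(sr^{|k|})$ for $3\le|k|<m$. Also $|w_{\pm2}|\le r^2$. Put
$$\tau=\Pi_mw,\qquad G=p^2-(w-\Pi_3w)(\varphi)-U_{<m}.$$
Then $G\to G_E$ in $C^\infty_{\rm loc}(W_E)$. We claim that, on every compact $K\subset D$,
$$G^+-G^-=\tau'\sin2\delta+R_{<m}+\mathcal E,\qquad\|\mathcal E\|_K=O(sr^m)+o(\|\tau\|_{H^2}). \tag{7}$$

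Let $\tilde h=(w-\tau)^{1/2}$. It depends smoothly on the finitely many $w_k$ with $|k|<m$. Taylor's formula and (6) give, in $C^1(K)$,
$$(\Pi_3w-\tau)'\sin2\delta-\bigl(U_{<m}\circ\ell_{\tilde h}^+-U_{<m}\circ\ell_{\tilde h}^-\bigr)=R_{<m}+O(sr^m).$$
Next, $d=h-\tilde h=\tau/(h+\tilde h)$ satisfies $\|d\|_{H^2}\le C\|\tau\|_{H^2}$, by (3). We have
$$U_{<m}\circ\ell_h^\pm-U_{<m}\circ\ell_{\tilde h}^\pm=(d\cos\delta\pm d'\sin\delta)\int_0^1(\partial_pU_{<m})\circ\ell^\pm_{\tilde h+\theta d}\,d\theta.$$
The integral tends to zero in $\|\cdot\|_K$, by (3) and because $U_{<m}\to0$ in $C^2_{\rm loc}$. Together with (1), this proves (7).

Put $\eta=\|\tau\|_{H^2}+|R_{<m}|$. If the lemma fails, then $\eta>0$ and $sr^m=o(\eta)$ along a subsequence. We may assume that $\tau/\eta\to\tau_*$ in $C^1$ and $R_{<m}/\eta\to R_*$. By (7) and Lemma 4, the function $\tau_*'\sin2\delta+R_*$ is null.

For each $|k|\ge m$ there is $\rho\in I$ with $k\rho\in\mathbb Z$, and $\sin2\pi\rho\ne0$. Since $R_*$ has no such modes, $\tau_*=0$. Then $R_*$ is a null element of $\bigoplus\mathcal R_k$, so $R_*=0$.

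Now Lemma 5, (3) and (7) give $\|\tau''\|_2=o(\eta)$. Hence $\eta=o(\eta)$, a contradiction. ∎

### The limit

Since $\Pi_3w\ne0$, Lemma 7 with $m=N+1$ shows that $s>0$ for large $n$. It also gives $w_k=O(sr^k)$ for every $k\ge3$. Along a diagonal subsequence,
$$w_2/r^2\to c,\qquad s\to\sigma,\qquad w_k/(sr^k)\to v_k\quad(k\ge3).$$
The definitions of $r$ and $s$ give $\max(|c|,\sigma)=1$ and $\max_{3\le k\le N}|v_k|=1$.

In (6), set $X_k=0$ for $k<0$ and $X_k=w_k/r^k$ for $k>0$, and divide by $s$. Each Fourier mode is now a finite sum of convergent terms.

The $k$th mode of the right side tends to zero. To see this, take $m>\max(k,N)$. By Lemma 7, the $k$th mode of $R_{<m}/(sr^k)$ tends to zero. It differs from the mode in question only by monomials that contain a negative index. These have weight greater than their charge $k$, so they also tend to zero.

In the limit we obtain (5), with all $U_k\in\mathcal O$ and $v\ne0$. So Theorem 6 implies Theorem 1 for the disc.

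## 6. Proof of Theorem 6: there are finitely many poles

Take the coefficient of $x^k$ in (5) and divide by $2i\sin\delta=t-t^{-1}$. With $p=\cos\delta$, this gives
$$\frac{\sin k\delta}{\sin\delta}\,U_k(p)=kv_kp+Z_k(p). \tag{8}$$
Here $Z_k$ is a linear combination of the $U_j$, $j<k$, and their derivatives, with coefficients in $\mathbb Q[c,\sigma,v_3,\dots,v_{k-1}][p]$. Indeed, $h'\sin\delta=xh_x(t-t^{-1})/2$, and a Laurent polynomial that is odd under $t\mapsto t^{-1}$ is $t-t^{-1}$ times a polynomial in $p$.

Let $\Sigma\subset\mathbb C$ be the set of all poles of all the $U_k$. By (8), each of its points is $\cos\delta_0$ for some $\delta_0\in(0,\pi)\cap\pi\mathbb Q$.

Let $\mathcal T$ be the ring of series $F\in\mathbb C(p)[[y]]$ with $F_k=O(p^{-k})$ as $p\to\infty$. Such a series is a unit of $\mathcal T$ exactly when $F_0(\infty)\ne0$. We call a series *regular* at a value of $p$, or of $t$, if all its coefficients are regular there.

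**Lemma 8.** *The series $p^\pm/t$, their inverses, and $F^\pm$ for $F\in\mathcal T$ are regular at $t=\infty$. Moreover $U/p^2\in\mathcal T$.*

*Proof.* We have
$$p^\pm/t=\tfrac12(h\pm xh_x)+\tfrac12t^{-2}(h\mp xh_x),$$
which is a unit among the series regular at $t=\infty$. So $(1/p)^\pm$ and $(y/p)^\pm$ are regular there, and the former vanishes there. Each term of $F\in\mathcal T$ is $g(1/p)(y/p)^k$, with $g$ rational and regular at $0$. This proves the first assertion.

If $U_j=O(p^{2-j})$ for $j<k$, then (5) gives $(t^k-t^{-k})U_k(\cos\delta)=O(t^2)$. Hence $U_k=O(p^{2-k})$, and the second assertion follows by induction. ∎

If $\Sigma=\emptyset$, each $U_k$ is a polynomial vanishing at infinity, so $U=0$ and $v=0$. **It therefore suffices to prove that $\Sigma=\emptyset$.**

**Proposition 9.** *The set $\Sigma$ is finite.*

*Proof.* Put $I'=\frac12I\subset\mathbb R/\mathbb Z$, and fix an integer $n_0>1/|I'|$. Write $\zeta_n=e^{2\pi i/n}$, and let $\phi$ be Euler's function. Since $U_k$ has no pole in $P$, equation (8) gives
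$$v_k=Y_k(\cos2\pi\theta)\quad\text{for all }\theta\in I'\cap\tfrac1{2k}\mathbb Z,\qquad Y_k:=-Z_k/(kp). \tag{9}$$

*Step 1: a counting fact.* Call $b\in\mathbb Z/n$ *good* if some $\theta\in I'\cap\frac1n\mathbb Z$ has $b\theta\in I'$, and *bad* otherwise. We claim that the number of bad residues has a bound $n_1$ independent of $n$.

Choose a real trigonometric polynomial $\Theta$ on $(\mathbb R/\mathbb Z)^2$ that has positive mean and is negative outside $I'\times I'$. Let $l$ bound its degree in each variable. For bad $b$,
$$0>\frac1n\sum_{j\bmod n}\Theta(j/n,bj/n)=\sum_{k_1+bk_2\equiv0\ (n)}\widehat\Theta(k_1,k_2).$$
So $k_1+bk_2\equiv0\pmod n$ for some nonzero $(k_1,k_2)\in[-l,l]^2$. If $n>l$, then $k_2\ne0$, and each such congruence has at most $l$ solutions $b$. Thus $n_1=l(2l+1)^2$ works for all $n$.

*Step 2: a field.* The field $\mathbb K_0=\mathbb Q(c,\sigma,v_3,\dots,v_{n_0})$ is finitely generated. Its intersection with $\bigcup_n\mathbb Q(\zeta_n)$ is therefore a number field. Choose $M$ such that $\mathbb Q(\zeta_M)$ contains this number field, and such that $M$ is divisible by each of the finitely many $n$ with $\phi(n)\le2n_0n_1$. Put $\mathbb K=\mathbb K_0(\zeta_M)$.

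Every automorphism of $\bigcup_n\mathbb Q(\zeta_n)$ that fixes $\zeta_M$ extends to an automorphism of the compositum that fixes $\mathbb K$. Consequently, with $d=\gcd(n,M)$,
$$\operatorname{Gal}(\mathbb K(\zeta_n)/\mathbb K)=\Gamma_n:=\{b\in(\mathbb Z/n)^\times:b\equiv1\bmod d\}.$$

*Step 3: all $v_k\in\mathbb K$ and all $U_k\in\mathbb K(p)$.* We use induction. By (8), the assertion for $U_k$ follows from that for $v_3,\dots,v_k$. So let $k>n_0$, assume $Y_k\in\mathbb K(p)$, and put $n=2k$.

If $d\ge n_0$, take $\theta\in I'\cap\frac1d\mathbb Z$ in (9). Then $\cos2\pi\theta\in\mathbb K$, so $v_k\in\mathbb K$.

If $d<n_0$, then $n\nmid M$, so $|\Gamma_n|=\phi(n)/\phi(d)>2n_1$. By (9), $v_k$ lies in $\mathbb K(\zeta_n)$ and is fixed by every good $b\in\Gamma_n$. Its stabilizer contains more than half of $\Gamma_n$, and hence all of it. Again $v_k\in\mathbb K$.

*Step 4: conjugating a pole.* Let $\cos(2\pi j/n)\in\Sigma$, with $\gcd(j,n)=1$. By Step 3, $\cos(2\pi j'/n)\in\Sigma$ whenever $\gcd(j',n)=1$ and $j'\equiv j\pmod d$.

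Apply inclusion–exclusion over the primes dividing $n$ but not $d$. The number of such $j'$ with $j'/n\in I'$ is at least
$$|I'|\,\phi(n)/M-2^{\omega(n)},$$
where $\omega(n)$ counts the prime divisors of $n$. This is positive for all large $n$. Since $\Sigma\cap P=\emptyset$, the denominator $n$ is bounded. ∎

## 7. Proof of Theorem 6: there are no poles

### A regular invariant at each resonance

If $\sigma\ne0$, put $\Bbbk=\mathbb C$ and $\kappa=\sigma$. If $\sigma=0$, put $\Bbbk=\mathbb C[\kappa]/(\kappa^2)$. In this subsection we work over $\Bbbk$, with $h=(1+cx^2+\kappa v)^{1/2}$.

Call $F$ *invariant* if $F^+=F^-$. By (1) and (5), the series
$$G=p^2-cy^2-\kappa U,\qquad J=\sqrt G=p+O(y^2)$$
are invariant.

We also allow the coefficients $F_k$ to be formal Laurent series at a point $p_0\in(-1,1)$. For a rational function or Laurent series $g$, put
$$g(J)=\sum_{j\ge0}g^{(j)}(p)(J-p)^j/j!.$$
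This is invariant, with $y^0$-coefficient $g$. Conversely,
$$\text{every invariant }F\text{ equals }F_0(J). \tag{10}$$
Indeed, a first nonzero term $g(p)y^k$, $k\ge1$, of the difference would satisfy $\sin(k\delta)g(\cos\delta)=0$, which is impossible.

**Lemma 10.** *Let $p_0=\cos\delta_0$ with $\delta_0\in(0,\pi)\cap\pi\mathbb Q$, and put*
$$\alpha(p)=\int_{p_0}^p(\arccos u-\delta_0)\,du.$$
*Then $H=\alpha(J)$ is regular at $p_0$.*

*Proof.* Both substitutions $F\mapsto F^\pm$ are isomorphisms $\Bbbk[[y,p-p_0]]\to\Bbbk[[x,\delta-\delta_0]]$. They define a formal billiard map
$$f(y,p)=\bigl(e^{2i\arccos p}y,\ p\bigr)+O(y^2),$$
which preserves $dy/y\wedge dp$, by the computation in Section 2.

Choose $q\ge1$ with $e^{2iq\delta_0}=1$. Then $f^q$ is tangent to the identity. So $f^q=\exp V$ for a unique formal vector field $V$ with zero 1-jet, and the Taylor coefficients of $\exp(jV)$ are polynomials in $j$.

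For integer $j$, the map $f^{qj}$ commutes with $f$, preserves $dy/y\wedge dp$, and equals $(e^{2iqj\alpha'(p)}y,p)+O(y^2)$. By polynomiality these identities hold for all $j$, and we differentiate them at $j=0$. Thus $V$ is $f$-invariant, preserves the form, and can be written as
$$V=y(V_1\partial_y+V_2\partial_p),\qquad V_1(0,p)=2iq\,\alpha'(p).$$

Its contraction with the form is $V_1\,dp-V_2\,dy$, which is regular, closed and $f$-invariant. The primitive vanishing at $(0,p_0)$ is a regular invariant with $y^0$-coefficient $2iq\alpha$. By (10) it equals $2iq\,\alpha(J)$. ∎

The function $\alpha$ has a zero of order exactly two at $p_0$. For $p_0=0$ it is even, so $p^2$ is a power series in $\alpha$. Then $G=J^2$ is a power series in $H$, and is regular at $0$. Hence
$$0\notin\Sigma. \tag{11}$$

### The case $\sigma=0$

Here $c\ne0$. Put $G^\circ=p^2-cy^2$ and $J^\circ=\sqrt{G^\circ}$. Let $p_0=\cos\delta_0\in\Sigma$. By (11), $J^\circ$ is a regular unit at $p_0$.

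The coefficient of $\kappa$ in $H$ is $-\alpha'(J^\circ)U/(2J^\circ)$, and $\alpha'(J^\circ)$ is a unit times $G^\circ-p_0^2$. So $(G^\circ-p_0^2)U$ is regular at $p_0$. It follows that
$$F=U\prod_{\lambda\in\{p_1^2\,:\,p_1\in\Sigma\}}(G^\circ-\lambda)$$
has polynomial coefficients. By Lemma 8 it is a polynomial in $(y,p)$. It vanishes on $y=0$.

Now work over $\mathbb C$, with $h=(1+cx^2)^{1/2}$. The formal map $f$ preserves the germ at $(0,p_0)$ of the conic $G^\circ=p_0^2$. By (5), the restriction of $F$ to this germ is $f$-invariant. Parametrize the conic by
$$y=\frac{2p_0\xi}{1-c\xi^2},\qquad p=p_0\,\frac{1+c\xi^2}{1-c\xi^2}.$$
Since $f$ preserves $G^\circ$ and $dy/y\wedge dp$, it preserves the form $dy/(yp)=d\xi/(p_0\xi)$ on the conic. So it acts by $\xi\mapsto e^{2i\delta_0}\xi$. By (11), $e^{2i\delta_0}\ne\pm1$.

On the conic, $F$ is a rational function of $\xi$ whose only possible poles on the sphere are $\pm c^{-1/2}$. Invariance under this rotation excludes both. So $F$ is constant on the conic, and the constant is zero.

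Thus $G^\circ-p_0^2$ divides $F$, which makes $U$ regular at $p_0$. This contradiction gives $\Sigma=\emptyset$.

### The case $\sigma\ne0$

*Step 1: $G_y/G_p$ is a rational function of $(y,p)$.* This series is regular outside $\Sigma\cup\{0\}$. At each point $p_0$ of that finite set it equals $H_y/H_p$, with $H$ as in Lemma 10. By Weierstrass preparation, $H_p$ is a unit times $p-\pi_{p_0}(y)$, for some $\pi_{p_0}\in\mathbb C[[y]]$. Hence the monic polynomial $B_1=\prod(p-\pi_{p_0}(y))$ satisfies
$$B_1\,G_y/G_p\in\mathbb C[p][[y]].$$

By Lemma 8, $G_y/p\in\mathcal T$, and $G_p/p$ is a unit of $\mathcal T$. Therefore
$$G_y/G_p\in\mathcal T\subset\mathbb C[[y/p,1/p]],$$
and its expansion in powers of $1/p$ has coefficients in $\mathbb C[y]$.

The absence of negative powers of $p$ in $B_1G_y/G_p$ is thus a linear system over $\mathbb C(y)$ for the finitely many lower coefficients of $B_1$. It is solvable over $\mathbb C((y))$, and hence over $\mathbb C(y)$. Clearing denominators and cancelling common factors gives
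$$G_y/G_p=A/B,\qquad A,B\in\mathbb C[y,p]\text{ coprime}.$$

Coprime polynomials in two variables have finitely many common zeros. So they have no common nonunit factor in the formal power series ring at any point, and that ring is factorial. In particular, if their ratio is a formal power series at a point, the denominator does not vanish there. This has two consequences.

- We have $B(0,\pm1)\ne0$.
- With $d=\max(\deg A,\deg B)$, the series $B/p^d$ is a unit of $\mathcal T$. For this, apply the observation to $A/p^d$ and $B/p^d$, which are coprime polynomials in $(y/p,1/p)$.

*Step 2: a polynomial in $J$ is regular at every $p\in\mathbb C$.* Put
$$\beta=A\,dy+B\,dp=\mu\,dG,\qquad\mu=B/G_p.$$
Since $G$ is invariant, the pullbacks satisfy $\beta^+=u\beta^-$, where $u=\mu^+/\mu^-\in\mathbb C(t)[[x]]$. We check that $u$ is regular at every point $t_0$ of the sphere.

- For $t_0\notin\{0,\pm1,\infty\}$, both substitutions are formal local isomorphisms at $(0,t_0)$. So each of $\beta^\pm$ has coprime coefficients in $\mathbb C[[x,t-t_0]]$. Two proportional forms with this property differ by a unit.
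- For $t_0=\pm1$, the series $\mu$ is a regular unit at $p=\pm1$.
- For $t_0=\infty$, the series $\mu/p^{d-1}$ is a unit of $\mathcal T$. By Lemma 8, both $u$ and $1/u$ are regular.
- For $t_0=0$, use the identity $u(x,1/t)=1/u(x,t)$.

So the coefficients of $u$ are constant in $t$. At $t=1$ the two substitutions coincide, so $u=1$.

Thus $\mu$ is invariant, and (10) gives $\mu=B(0,J)/(2J)$. Let $T$ be a polynomial primitive of $B(0,\cdot)$. It is nonconstant, and
$$\beta=B(0,J)\,dJ=d\bigl(T(J)\bigr).$$
Since $\beta$ is a polynomial form, $T(J)$ is a polynomial in $(y,p)$.

*Step 3: transcendence of the arccosine.* Suppose $p_0\in\Sigma$, and put $\mathcal S=\mathbb C[[y,p-p_0]]$. Choose a holomorphic coordinate $z(p)$ centred at $p_0$ with $\alpha=z^2$. Let $\iota$ be the local involution $z\mapsto-z$. Write
$$T=T_1(z^2)+z\,T_2(z^2).$$
By Lemma 10 and Step 2,
$$z(J)^2=H\in\mathcal S,\qquad z(J)\,T_2(H)=T(J)-T_1(H)\in\mathcal S.$$

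If $T_2\ne0$, then $z(J)$ lies in the fraction field of $\mathcal S$ and is integral over $\mathcal S$. Since $\mathcal S$ is factorial, $z(J)\in\mathcal S$. Composing with $z^{-1}$ gives $J\in\mathcal S$. Then $U$ is regular at $p_0$, which is false.

Hence $T_2=0$, that is, $T\circ\iota=T$. So $\iota$ is an algebraic function. Differentiating $\alpha\circ\iota=\alpha$ twice gives
$$(\alpha'\circ\iota)\,\iota''=\alpha''-(\alpha''\circ\iota)\,\iota'^2.$$
The right side is algebraic, because $\alpha''=-(1-p^2)^{-1/2}$. But $\alpha'=\arccos p-\delta_0$ is transcendental, and so is $\alpha'\circ\iota$. Therefore $\iota''=0$, which means $\iota(p)=2p_0-p$.

Thus $\alpha$ is even about $p_0$, and
$$0=\alpha'''(p_0)=-p_0(1-p_0^2)^{-3/2}.$$
This gives $p_0=0$, contradicting (11).

So $\Sigma=\emptyset$ in both cases. This proves Theorem 6 and completes the proof of Theorem 1. ∎
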